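\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\sff}{\mathsf f}
\newcommand{\sw}{\mathsf w}

\begin{document}

\title[Einstein metrics on a Calabi--Yau threefold]{Quadric bundles and positive
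Einstein metrics on a Calabi--Yau threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed manifold can carry both a Ricci-flat metric and an
Einstein metric of positive scalar curvature, answering a question of LeBrun.
The manifold underlies a simply-connected Calabi--Yau threefold recently
found by Shen, and it has infinitely many positive Einstein metrics.

The metrics are obtained by gluing Taub--NUT spaces into a collapsing quotient
of $S^3\times S^3$ along a surface of prescribed mean curvature. The
construction gives Einstein metrics on an infinite family of quadric surface
bundles over $\CP^1$, one of which is diffeomorphic to Shen's threefold.
\end{abstract}

\maketitle

\section{Introduction}

A Riemannian metric $g$ is Einstein if $\Ric(g)=\lambda g$ for a constant
$\lambda$. Besse \cite[p.~19]{Be} asked whether the sign of $\lambda$ is
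determined by the underlying closed manifold. Catanese and LeBrun \cite{CL}
found counterexamples in each dimension $4m\ge8$. More were given by
R\u{a}sdeaconu and \c{S}uvaina \cite{RS}, and infinitely many by LeBrun and Li
\cite{LL}. In all of these, one constant is positive and the other negative.
LeBrun \cite{Le} asked whether a \emph{Ricci-flat} metric can coexist with an
Einstein metric having $\lambda\ne0$, and singled out the case $\lambda>0$ in
dimensions 6 and 7. He also showed that the classical constructions are of
little help here. No closed 7-manifold has both a Sasaki--Einstein metric and a
metric with holonomy in $G_2$, and no Fano threefold with $b^2>1$ is
diffeomorphic to a Calabi--Yau threefold.

In this paper, we answer LeBrun's question affirmatively. We prove that there is
a simply-connected projective Calabi--Yau threefold whose underlying 6-manifold
admits infinitely many non-homothetic Einstein metrics with $\lambda>0$
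(Theorem~\ref{cy}). The threefold is due to Shen \cite{Sh}, and we use only its
existence and its topological invariants. We identify its underlying manifold
with that of a bundle $Q_4$ of quadric surfaces over $\CP^1$ with eight singular
fibres. Independently of \cite{Sh}, we construct Einstein metrics on the
analogous bundles $Q_k$ with $2k$ singular fibres, for every $k\ge1$
(Theorem~\ref{quadrics}). Each $Q_k$ has a circle action with orbit space
$S^2\times S^3$. The Euler class of this action can be made arbitrarily large
without changing the diffeomorphism type. This supplies a small parameter for a
gluing construction on a \emph{fixed} manifold.

That a Calabi--Yau threefold can have a smooth circle action was discovered by
Han, Li, Liu and Shen (see \cite[\S1]{Sh}), and \cite{Sh} gives an example with an
$SO(3)$-action. Like them, we recognize the threefold by Wall's theorem
\cite{Wa}. Taub--NUT spaces were used by Foscolo \cite{Fo} to describe
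Ricci-flat metrics on the $K3$ surface with collapsing circles. The construction
closest to ours is that of Zhou \cite{Zh}, who obtains nearly K\"ahler
structures on $S^2\times S^4$ and other manifolds by circle surgery on
$S^3\times S^3$ with Taub--NUT bubbles. We start from the product metric and
solve the second-order Einstein equation, and the surface along which we glue may
have any genus. The reduction to an equation for the mean curvature of this
surface follows the pattern of Brendle \cite{Br} and Pacard and Ritor\'e
\cite{PR}. It remains an interesting problem to find a $G_2$-manifold with a
positive Einstein metric, or a Ricci-flat manifold with a negative one.

The paper is organized as follows. In \S\ref{tn} we collect the facts needed
about the Taub--NUT space. The 6-manifolds are defined in \S\ref{circle}, where
their topology is also determined. In \S\ref{bal} we show that the fixed surface
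of the circle action can be placed in a non-degenerate equilibrium. The gluing
theorem is proved in \S\ref{glue} and applied in \S\ref{ex}. An appendix contains
a lemma on extending displacements of a surface.

\section{The Taub--NUT space}\label{tn}

All Laplacians are non-negative and $\Delta_L$ is the Lichnerowicz Laplacian.
If $\beta(h)$ is the vector field dual to $-\dv h+\frac12d\tr h$, then the
linearization of the Ricci tensor is given by
$2\Ric_g'(h)=\Delta_Lh-\cL_{\beta(h)}g$ \cite[1.174]{Be}.

Let $Y=\C^2$ and let $x:Y\to\R^3$ be the Hopf map. Let $T$ generate the circle
action and let $\theta_Y$ be the standard connection form, of period $2\pi$. Put
$r=|x|$, $\rho=1+r$ and $V=1+1/(2r)$, and orient $\R^3$ so that
$d\theta_Y=*dV$. The Taub--NUT metric
\[
g_Y=V|dx|^2+V^{-1}\theta_Y^2
\]
is smooth, complete, $U(2)$-invariant and hyper-K\"ahler \cite{GH}. We take its
K\"ahler forms $\omega_a=dx_a\wedge\theta_Y+V{*dx_a}$ to be self-dual. Write
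$g_0=g_Y+|dy|^2$ for the product metric on $Y\times\R^2$. \emph{All tensors in
this paper are circle-invariant.} Where $\rho$ is large, elliptic estimates are
applied on balls of radius comparable to $\rho$, after unwrapping the circle.

A trace-free symmetric tensor on $Y$ is a section of
$\Lambda^+\otimes\Lambda^-$, and so is a triple of anti-self-dual forms. On these,
$\Delta_L$ acts as the Hodge Laplacian. The form
$\omega=dT^\flat=d(V^{-1}\theta_Y)$ is closed and anti-self-dual, with norm
proportional to $(1+2r)^{-2}$. As $x_a$ is a moment map for $\omega_a$, the
Hessian
\[
Z_a=\nabla^2x_a
\]
is a constant multiple of $\omega_a\otimes\omega$. Hence $\Delta_LZ_a=0$, and the
$Z_a$ are pointwise orthogonal and of equal length.

\begin{lemma}[{cf.~\cite[Lemma A.1]{Wl}}]\label{liou}
Let $\delta>0$ and let $h$ be a symmetric $2$-tensor on $Y\times\R^2$ with
$\Delta_Lh=0$ and $|h|\le C\rho^{-\delta}$. Then $h=\sum c_aZ_a$ for some
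constants~$c_a$.
\end{lemma}

\begin{proof}
Interior estimates give $|\nabla^jh|\le C_j\rho^{-\delta-j}$. Thus each
$h'=\partial_{y_i}\partial_{y_j}h$ is bounded in $L^2(Y)$, uniformly in $y$. The
components of $h'$ are functions, 1-forms and anti-self-dual forms on $Y$, and on
each of them the $Y$-part of $\Delta_L$ is the Hodge Laplacian. Therefore
$u(y)=\|h'(\cdot,y)\|^2_{L^2}$ satisfies
$\sum\partial^2_{y_i}u\ge2\sum\|\partial_{y_i}h'\|_{L^2}^2$. A bounded subharmonic
function on $\R^2$ is constant, so $h$ is a polynomial in $y$. Being bounded, it is
independent of $y$.

Decaying harmonic functions and 1-forms on $Y$ vanish, by the maximum principle
and the Bochner formula. If $\alpha$ is a decaying harmonic anti-self-dual form,
then $d^*\alpha$ is such a 1-form, so $\alpha$ is closed. Hence
$\alpha=df\wedge\theta_Y-V{*df}$, where $f$ is a smooth function on $Y$ of sublinear
growth, and $d\alpha=0$ says that $Vf$ is harmonic on $\R^3\setminus0$. It follows
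that $Vf=c+c'/r$. Thus $df$ is a multiple of $d(V^{-1})$ and $\alpha$ is a multiple
of $\omega$.
\end{proof}

For a symmetric 2-tensor $h$ on $Y$, let $\varphi_h(r)\in\R^3$ be the average of
$\langle h,Z_a\rangle/|Z_a|^2$ over $\{|x|=r\}$. A tensor on $Y\times\R^2$ is first
restricted to $Y\times\{y\}$. Put $m=r^2(1+2r)^{-4}$. The measure
$|Z_a|^2d\vol$ pushes forward to a multiple of $Vm\,dr$, which we normalize to a
probability measure $\mu$ on $[0,\infty)$. Note that $d\mu\le C\rho^{-2}dr$ and
$|\varphi_h|\le C\rho^2\sup_{|x|=r}|h|$.

\begin{lemma}\label{radial}
On $Y$ we have $\varphi_{\Delta_Lh}=\cD\varphi_h$, where
$\cD\psi=-(Vm)^{-1}(m\psi')'$. For large $r$,
$\cD r^p=p\,(3-p+O(1/r))\,r^{p-2}$.
\end{lemma}

\begin{proof}
Every $U(2)$-invariant anti-self-dual form is a function of $r$ times $\omega$.
Hence $\nabla_{\nabla r}Z_a=(\nabla r\cdot\log|Z_a|)Z_a$, and for $\psi=\psi(r)$,
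\[
\Delta_L(\psi Z_a)=-|Z_a|^{-2}\dv(|Z_a|^2\nabla\psi)\,Z_a=(\cD\psi)Z_a .
\]
Pair this with $h$, for compactly supported $\psi$, and use that $\cD$ is symmetric
with respect to $\mu$. The last formula is a direct calculation.
\end{proof}

We next find the force on a bent Taub--NUT space in a magnetic field. Let $a,b$
index $\R^3$ and $i,j$ index $\R^2$. Take constants $A^a_{ij}=A^a_{ji}$ and
$\gamma_{iab}=-\gamma_{iba}$, and a constant 2-form $F$ on $\R^5$. Put
\begin{equation}\label{g1}
\begin{split}
g_1={}&-2A^a_{ij}x_a\,dy_i\,dy_j+2\gamma_{iab}x_b\,dx_a\,dy_i\\
&+2V^{-1}\theta_Y\bigl(\tfrac12F_{ab}x_a\,dx_b+F_{ai}x_a\,dy_i
+\tfrac12F_{ij}y_i\,dy_j\bigr).
\end{split}
\end{equation}
Define vectors $H,F^\perp\in\R^3$ by $H^a=A^a_{ii}$ and $F|_{\R^3}=*F^\perp$.

\begin{lemma}\label{force}
The tensor $E_1=\Ric'_{g_0}(g_1)$ is $O(\rho^{-2})$ on $Y\times\{0\}$. There is a
universal constant $\kappa\in\R$ such that
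$\int\varphi_{E_1}\,d\mu=H+\kappa F^\perp$.
\end{lemma}

\begin{proof}
At infinity, $g_0$ is locally flat and $g_1$ has linear coefficients, up to
relative errors $O(\rho^{-1})$. The linearized Ricci operator of flat space
annihilates tensors with linear coefficients, which gives the decay. The integral
is a linear function of $(A,\gamma,F)$, equivariant under $O(2)\times SO(3)$. The
$O(2)$-invariant part of these data consists of $H$ and $F^\perp$. By Schur's lemma
the integral is therefore $cH+\kappa F^\perp$. If $\gamma=0$ and $F=0$, then $E_1$
restricts on $Y$ to $-\frac12\nabla^2\tr g_1=H^aZ_a$. Hence $c=1$.
\end{proof}

The value of $\kappa$ will not be needed.

\section{Circle actions with orbit space $S^2\times S^3$}\label{circle}

Let $\hat B=S^3\times S^3$ with the product $\hat g$ of the unit round metrics, so
that $\Ric(\hat g)=2\hat g$. The Hopf action on the first factor makes $\hat B$ a
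principal circle bundle over $B=S^2\times S^3$. We have $\hat g=g_B+\eta_0^2$, where
$\eta_0$ is a connection form whose curvature $F$ is twice the area form of the
first factor of $B$. We regard the second factor as the suspension of the unit
2-sphere, with latitude $t\in[0,\pi]$. Then $SO(3)\times SO(3)$ acts on $B$,
preserving $g_B$ and $F$.

Let $\Sigma\subset B$ be a closed surface, not necessarily connected, with normal
bundle $N$. Let $P\to B\setminus\Sigma$ be a principal circle bundle of degree $\pm1$
on each linking sphere. We orient $N$ so that $P$ is modelled on
$Y\setminus0\to\R^3\setminus0$ in each normal fibre. Near $\Sigma$ we then have
$P\cong W\setminus0$, where $W$ is a Hermitian bundle of rank two with
$\mathfrak{su}(W)=N$. Indeed, take any spin$^c$ structure on $N$; by the Gysin
sequence, twisting it by line bundles realizes every circle bundle of the given
degree. For $n\in\Z$ put
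\[
P_n=P\otimes\hat B^{\otimes n},\qquad M_n=P_n\cup\Sigma .
\]
Near $\Sigma$, we identify $\hat B$ with the pull-back of $\hat\Sigma=\hat B|_\Sigma$
by the normal exponential map, and $M_n$ with $W\otimes\hat\Sigma^{\otimes n}$. Thus
$M_n$ is a closed smooth 6-manifold with a circle action, and a neighbourhood of
the fixed set $\Sigma$ is a bundle with fibres open in $Y$.

Our examples come from quadric bundles. For $k\ge1$ and $l\in\Z$, let
$\mathbb P\to\CP^1$ be the $\CP^3$-bundle obtained as the quotient of
$(\C^2\setminus0)\times(\C^4\setminus0)$ by
\[
(z_0,z_1;w_0,w_1,u,v)\sim
(az_0,az_1;bw_0,bw_1,a^lbu,a^{k-l}bv),\qquad a,b\in\C^*.
\]
Define $Q_{k,l}\subset\mathbb P$ by
\[
uv=q,\qquad q=z_1^k(w_1^2+w_0^2)-z_0^k(w_1^2-w_0^2).
\]
The curve $C=\{q=0\}\subset\CP^1\times\CP^1$ is given in affine coordinates by
$z^k=(w^2-1)/(w^2+1)$. It is smooth, and hence so is $Q_{k,l}$. Let $\sff$ and
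$\sw$ be the classes of the divisors $z_0=0$ and $w_0=0$.

\begin{prop}\label{top}
The manifold $Q_{k,l}$ is simply-connected and spin, with torsion-free homology
and $b^3=2k-2$. The classes $\sff,\sw$ form a basis of $H^2(Q_{k,l},\Z)$, and
\begin{equation}\label{inv}
\sff^2=0,\quad \sw^2\sff=2,\quad \sw^3=-k,\quad p_1\sff=0,\quad p_1\sw=-4k.
\end{equation}
\end{prop}

\begin{proof}
The map $Q_{k,l}\to\CP^1$ is a Lefschetz fibration with fibre
$\CP^1\times\CP^1$ and $2k$ singular fibres, over $z^{2k}=1$. Each vanishing cycle is
the difference of the two rulings. Let $Q'$ be the preimage of a disc containing
the critical values. Up to homotopy, $Q'$ is a fibre with 3-cells attached along
the vanishing cycles. So $Q'$ is simply-connected and $H_2(Q')=\Z$ is generated by
a line. The complement of $Q'$ is a trivial bundle over a disc. It follows that
$Q_{k,l}$ is simply-connected and that $H_2(Q_{k,l})=\Z^2$ is generated by a line
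and a section. Thus $\sff,\sw$ form a basis of $H^2$, and there is no torsion by
Poincar\'e duality. The Euler number is $8-2k$, which gives $b^3$.

On $\mathbb P$ we have $\sff^2=0$, $\sw^3\sff=1$ and
$\sw^2(\sw+l\sff)(\sw+(k-l)\sff)=0$, whence $\sw^4=-k$. The class of $Q_{k,l}$ is
$2\sw+k\sff$. By adjunction, $c_1=2\sw+2\sff$ and
\[
p_1=2\sw^2+(\sw+l\sff)^2+(\sw+(k-l)\sff)^2-(2\sw+k\sff)^2=-2k\,\sw\sff .
\]
The remaining claims follow.
\end{proof}

By Wall's theorem \cite[Theorem 5]{Wa}, a closed simply-connected spin 6-manifold
with torsion-free homology is determined up to diffeomorphism by $b^3$, the cubic
form on $H^2$ and $p_1$. Therefore the smooth manifold $Q_{k,l}$ does not depend on
$l$. We denote it by $Q_k$.

For $0<t_0<\pi$, place $C$ in the hypersurface
$\{t=t_0\}\cong\CP^1\times\CP^1$ of $B$. Let $\Sigma_k$ be the union of $C$ and the
two spheres $\{t=0\}$ and $\{t=\pi\}$.

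\begin{prop}\label{orbit}
There is a circle bundle $P\to B\setminus\Sigma_k$ as above such that $M_n$ is
diffeomorphic to $Q_k$ for every $n$.
\end{prop}

\begin{proof}
Let the circle act on $Q_{k,l}$ by $(u,v)\mapsto(e^{i\tau}u,e^{-i\tau}v)$. The fixed
set consists of the curve $\{u=v=0\}\cong C$ and the two sections which make up
$\{w_0=w_1=0\}$. The weights are $\pm1$, and the action is free elsewhere. Away from
the sections, normalize $(z_0,z_1)$ and $(w_0,w_1)$ to unit length. Since $uv=q$,
an orbit is determined by $[z]$, $[w]$ and $|u|^2-|v|^2\in\R$. The last function
tends to $\pm\infty$ at the two sections. Reparametrizing it by $t$, we obtain a
homeomorphism from the orbit space to $B$ which takes the fixed set to $\Sigma_k$.

Let $P$ be a smooth bundle topologically isomorphic to the free part of
$Q_{k,0}$. Changing $l$ twists $u$ by $\mathcal O(l)$ and $v$ by $\mathcal O(-l)$. Hence
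$P_n$ is isomorphic to the free part of $Q_{k,l}$, for $l=n$ or $l=-n$. Both $M_n$
and $Q_{k,l}$ are compact and map to $B$, bijectively over $\Sigma_k$, so this
isomorphism extends to a homeomorphism. Rational Pontryagin classes are
topological invariants \cite{No} and $H^4$ has no torsion. Thus Wall's theorem
gives a diffeomorphism.
\end{proof}

\section{Balanced surfaces}\label{bal}

Let $K\subset SO(3)\times SO(3)$ be a finite group such that neither of its
projections to $SO(3)$ fixes a non-zero vector. Suppose that $K$ preserves $\Sigma$
and the orientation of $N$. We write $H$ for the mean curvature vector of $\Sigma$,
and define the normal field $F^\perp$ by $F|_N=*F^\perp$.

For a small section $\zeta$ of $N$, let
$\Sigma_\zeta=\{\exp_y\zeta(y):y\in\Sigma\}$. Parallel transport, orthogonal
projection and polar decomposition give an isometry $\nu_\zeta$ from $N$ to the
normal bundle of $\Sigma_\zeta$, which is a smooth function of the 1-jet of
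$\zeta$. Put
\[
\cM(\zeta)=-\nu_\zeta^{-1}\bigl(H+\kappa F^\perp\bigr)\big|_{\Sigma_\zeta}.
\]
Let $D$ be the normal connection of $\Sigma$. Let $\Delta_\zeta$ be the Laplacian
on $N$ defined by $D$ and the induced metric of $\Sigma_\zeta$.

\begin{defi}
We call $\Sigma$ \emph{balanced} if $\cM(0)=0$. It is \emph{non-degenerate} if, in
addition, the linearization $J=\cM'(0)$ is injective on $K$-invariant sections.
\end{defi}

The operator $J$ differs from $\Delta_0$ by terms of lower order. In the
non-degenerate case it is therefore an isomorphism from $C^{2,\alpha}$ to
$C^{0,\alpha}$ on invariant sections.

For $\Sigma_k$ we take the group $K$ generated by the maps sending $(z,w)$ to
\[
(e^{2\pi i/k}z,w),\qquad(z,-w),\qquad(1/z,iw),\qquad(e^{\pi i/k}z,1/w).
\]
These preserve $C$ and the orientations of $B$ and $\Sigma_k$. Neither projection
of $K$ has a fixed vector.

\begin{prop}\label{nondeg}
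For a suitable $t_0$, the surface $\Sigma_k$ is balanced and non-degenerate.
\end{prop}

\begin{proof}
If $e_1,e_2$ is an oriented orthonormal frame of $\Sigma$ and $\nu$ is normal, then
\[
\langle F^\perp,\nu\rangle=\pm(*F)(\nu,e_1,e_2)=\pm2\vol_{S^3}(\nu,e_1,e_2).
\]
So on each component $-(H+\kappa F^\perp)$ is the gradient of
$\mathcal A=\mathrm{Area}+c\int b$. Here $c=\pm2\kappa$ and $b$ is a primitive of
$\vol_{S^3}$ near that component. At a critical point, $J$ is the Hessian of
$\mathcal A$.

The two spheres are totally geodesic, and the second term of $\mathcal A$ varies
to third order there. Thus they are critical and $J=\Delta_0$. Its kernel consists
of the constant vectors in the tangent space to $S^3$ at a pole, and only $0$ is
$K$-invariant.

Near $C$, let $\sigma_1$ be the area form of the first factor and $\sigma_2$ that
of the unit $w$-sphere. The form $\Omega=\sigma_1+\sin^2t\,\sigma_2$ is at most 1 on
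unit oriented 2-planes, with equality exactly on the complex lines tangent to
level sets of $t$. Choosing $b$ to be a function of $t$ times $\sigma_2$, we have
\[
\mathcal A=\int\sigma_1+\int p(t)\,\sigma_2+\int\bigl(1-\Omega(e_1,e_2)\bigr)dA,
\qquad p'(t)=\sin t\,(2\cos t+c\sin t).
\]
Define $t_0$ by $2\cot t_0=-c$. Then $p'(t_0)=0$ and $p''(t_0)=-2$. The integrals
of $\sigma_1$ and $\sigma_2$ are topological, and the last integrand vanishes to
second order on $C$. Hence $C$ is critical. Write a normal field as
$f\partial_t+\nu$, with $\nu$ a section of the holomorphic normal bundle of $C$ in
$\CP^1\times\CP^1$. Expanding the last integrand, we find that the Hessian is
\[
\int_C|df|^2dA-2\int_Cf^2\,w^*\sigma_2+c'\int_C|\bar\partial\nu|^2dA,
\qquad c'>0.
\]

Suppose that $f\partial_t+\nu$ is invariant and lies in the kernel. The first
generator of $K$ is the deck transformation of $w:C\to\CP^1$, so $f$ descends to
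the $w$-sphere. By conformal invariance of the Dirichlet integral, it solves
$\Delta f=2f$ there. Thus $f$ is an invariant linear function on $\R^3$, and $f=0$.

The field $\nu$ is holomorphic. As $H^1(\CP^1\times\CP^1,\mathcal O)=0$, it is
represented by a rational function $\tilde q/q$, with $\tilde q$ of the same
bidegree as $q$, unique up to an additive constant. By averaging, we may take
$\tilde q/q$ to be invariant. The first two generators of $K$ force
$\tilde q=a_0+a_1z^k+a_2w^2+a_3z^kw^2$. The third gives $a_0=a_1$ and $a_2=-a_3$,
and the fourth gives $a_2=-a_0$. So $\tilde q=a_0q$ and $\nu=0$.
\end{proof}

\section{Compact Einstein manifolds}\label{glue}

We can now state the gluing theorem.

\begin{theorem}\label{main}
Let $\Sigma$, $P$ and $K$ be as in \S\ref{circle} and \S\ref{bal}, with $\Sigma$
balanced and non-degenerate. Then, for every sufficiently large $n$, the manifold
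$M_n$ has a circle-invariant metric $g_n$ with $\Ric(g_n)=2g_n$ and volume
$O(1/n)$.
\end{theorem}

Throughout this section,
\[
\eps=1/n,\qquad R=\eps^{-1/10},\qquad \ell=\eps^{39/40},\qquad
\delta=1/20,\qquad\alpha=1/100 .
\]
Let $\cB$ be the set of $K$-invariant sections $\xi$ of $N$ with
$\|\xi\|_{C^{2,\alpha}}\le\varrho$, where $\varrho>0$ is small and will be fixed
later. Constants $C$ are independent of $n$, $\varrho$ and $\xi\in\cB$. We
construct an approximate solution for each $\xi$, solve the Einstein equation
modulo translations of the Taub--NUT fibres, and then choose $\xi$.

\subsection{The approximate metrics}

A unitary connection on $W$ inducing $D$ defines a connection $\theta_W$ on
$W\setminus0$, equal to $\theta_Y$ on each fibre. We need a connection $\theta_0$ on
$P$ which has this form near $\Sigma$ and has $K$-invariant curvature. Note that
$K$ fixes $c_1(P)$, because $\gamma\mapsto\gamma^*c_1(P)-c_1(P)$ is a homomorphism
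from $K$ to $H^2(B,\Z)=\Z$. So we may choose invariant curvature on $\det W$, extend
$\theta_W$ to $P$, and average the curvature over $K$. Near $\Sigma$, a connection
with the averaged curvature differs from $\theta_W$ by a closed 1-form. This is
absorbed by a gauge transformation and a flat twist of $W$.

Elements of $K$ now have connection-preserving local lifts to $M_n$, unique up to
the circle action. Thus $K$ acts on circle-invariant tensors. From now on, all
tensors are also $K$-invariant.

For $\xi\in\cB$ put $\zeta=\exp(-\ell^2\Delta_0)\xi$. Standard heat kernel estimates
give $\|\zeta\|_{C^{2,\alpha}}\le C\|\xi\|_{C^{2,\alpha}}$ and
\begin{equation}\label{heat}
\|\zeta\|_{C^j}\le C_j\varrho\,\ell^{2-j}\quad(j\ge2),\qquad
\|\xi-\zeta\|_{C^j}\le C\varrho\,\ell^{2-j}\quad(j\le2).
\end{equation}
Let $s$ be the distance to $\Sigma$ in $B$. We lift $\zeta$ and $\nu_\zeta$
horizontally to $\hat\Sigma$. The following lemma is proved in the Appendix.

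\begin{lemma}\label{ext}
There is a diffeomorphism $\Psi$ of $\hat B$, equivariant for the circle and $K$ and
depending continuously on $\zeta$, with the following properties.
\begin{enumerate}
\item[(a)] Along $\hat\Sigma$, it agrees to second order with the map
$\exp_yx\mapsto\exp_{\exp_y\zeta}(\nu_\zeta x)$, where $x\in N_y$.
\item[(b)] $\|\Psi-\mathrm{id}\|_{C^1}\le C\varrho$, and
$|\nabla^j\Psi|\le C_j(s+\ell)^{2-j}$ for $j\ge2$.
\end{enumerate}
\end{lemma}

Write $\Psi^*\hat g=\bar g+\eta^2$, with $\bar g$ a metric on $B$ and $\eta$ a
connection form. Let $\chi(s)$ be a fixed cut-off function, equal to 1 near $\Sigma$
and supported where $\theta_0=\theta_W$. Put $r=s/\eps$, $\rho=1+r$ and
$V=1+\chi/(2r)$. Define
\begin{equation}\label{g}
g=\eps^{-2}\bigl(\bar g+(V-1)|Dx|^2\bigr)+V^{-1}(\theta_0+n\eta)^2,
\end{equation}
where $|Dx|^2$ is the vertical part of the metric on the total space of $N$. This
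extends smoothly over $\Sigma$. Indeed, $\eps^{-2}V|Dx|^2+V^{-1}\theta_W^2$ is the
vertical metric of a bundle of Taub--NUT spaces, and $V^{-1}$, $V^{-1}\theta_W$ and
pull-backs from $B$ are smooth. We have scaled $g$ so that the Taub--NUT fibres have
unit size. The error is therefore
\[
E=\Ric(g)-2\eps^2g .
\]

Near $y_0\in\Sigma$ we use the following \emph{standard chart}. Choose coordinates
$y$ in which $\bar g|_\Sigma$ is Euclidean to first order at $y_0$, and a unitary
frame of $W$ which is parallel at $y_0$. Choose a section of $\hat\Sigma$ in which
$\eta|_\Sigma=\frac12F_{ij}y_i\,dy_j$ to first order. By Lemma~\ref{ext}(b), the
coordinates and the section can be obtained from fixed ones by polynomial changes
with bounded coefficients. Then dilate $x$ and $y$ by $1/\eps$. This identifies a
region of $M_n$ with a region of $Y\times\R^2$, and
\begin{equation}\label{close}
|\nabla^j(g-g_0)|\le C_j\,\eps\rho^{1-j}\qquad\text{for }|y|\le\rho .
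\end{equation}
By Lemma~\ref{ext}(a), the 1-jet of $\Psi^*\hat g$ at $y_0$ is that of $\hat g$ in
Fermi coordinates about the preimage of $\Sigma_\zeta$. Consequently, its
contribution to $g$ is $\eps g_1$, with $g_1$ as in \eqref{g1}. Here $A$ is the second
fundamental form of $\Sigma_\zeta$, and $\gamma$ records its normal connection.

We use weighted H\"older norms, in which the seminorm is taken over balls of
radius a small multiple of $\rho$:
\begin{gather*}
\|h\|=\sup\Bigl(\sum_{j\le2}\rho^{\delta+j}|\nabla^jh|
+\rho^{\delta+2+\alpha}[\nabla^2h]_\alpha\Bigr),\\
\|f\|'=\sup\bigl(\rho^{\delta+2}|f|+\rho^{\delta+2+\alpha}[f]_\alpha\bigr).
\end{gather*}
For a section $a$ of $N$, let $|a|_\eps$ be its $C^{0,\alpha}$ norm in the dilated
metric $\eps^{-2}\bar g|_\Sigma$.

Restricting a tensor $h$ to the Taub--NUT fibres gives a section $\varphi_h(r)$ of $N$
for each $r$. Let $\chi_R(r)$ be a cut-off function, equal to 1 for $r\le R$ and 0
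for $r\ge2R$, with derivatives $O(R^{-j})$. Fix a compactly supported function
$\psi(r)$ with $\int\psi\,d\mu=1$. Define
\[
\Pi h=\int\chi_R\,\varphi_h\,d\mu,\qquad \iota a=\psi\sum a_bZ_b ,
\]
where $\iota a$ is extended by zero on the orthogonal complement of the fibres.
Then $\Pi\iota=1$, $|\Pi f|_\eps\le C\|f\|'$ and $\|\iota a\|'\le C|a|_\eps$.

\begin{lemma}\label{error}
We have $\|E\|'\le C\eps^{19/20}$ and
$|\Pi E+\eps\cM(\zeta)|_\eps\le C\eps^{1+1/50}$.
\end{lemma}

\begin{proof}
We claim that $|\nabla^jE|\le C_j\eps\rho^{-2-j}$ everywhere and that, in a standard
chart, along $y=0$,
\begin{equation}\label{E2}
|E-\eps E_1|\le C\eps\rho^{-2}\cdot\eps\rho/\ell .
\end{equation}
Where $\rho$ is bounded, these follow from $g=g_0+\eps g_1+O(\eps^2/\ell)$, which
holds with all derivatives. Where $s$ is bounded below, $\eps^2g$ is locally an
$O(\eps)$ perturbation of the Einstein metric $\Psi^*\hat g$, which gives the first
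claim there.

In between, take a ball of radius comparable to $\sigma$ on which
$\rho\sim\sigma$, unwrap the circle, and dilate by $1/\sigma$. The metric is then a
smooth function of two arguments. One is the size $\tau=1/\sigma$ of the Taub--NUT
space. The other is the deviation $b$ from the flat model of $\Psi^*\hat g$ and of
the connection on $W$. By Lemma~\ref{ext}(b), in every $C^j$ norm we have
$b=O(\eps\sigma)$, and $b$ differs from its linear part $b_1$ by
$O(\eps^2\sigma^2/\ell)$. Let $\mathcal R(\tau,b)$ be the Ricci tensor. Since $g_0$ is
Ricci-flat, $\mathcal R(\tau,b)-\mathcal R(0,b)$ vanishes both for $\tau=0$ and for
$b=0$. It therefore equals $\tau\,\mathcal R_\tau[b]+O(\tau\|b\|^2)$, with
$\mathcal R_\tau$ linear and uniformly bounded. The term
$\tau\,\mathcal R_\tau[b_1]$ is $\eps E_1$, rescaled. Moreover $\mathcal R(0,b)$ is the
Ricci tensor of $\Psi^*\hat g$, and in the original scale it equals $2\eps^2g$ up to
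$O(\eps^2/\rho)$. Scaling back proves both claims.

As $\rho\le C/\eps$, the first claim gives $\|E\|'\le C\eps^{1-\delta}$. By
Lemma~\ref{force} and \eqref{E2},
\[
|\Pi E+\eps\cM(\zeta)|\le C\eps\Bigl(R^{-1}
+\int\min(1,\eps\rho/\ell)\,\rho^{-2}dr\Bigr)\le C\eps^{1+1/45}.
\]
Both $\Pi E$ and $\eps\cM(\zeta)$ are $O(\eps)$ in the dilated $C^1$ norm.
Interpolation gives the H\"older bound.
\end{proof}

\subsection{The linearized equation}

Let $L=\Delta_L-4\eps^2$, taken with respect to $g$. The tensors $Z_a$ decay too
slowly for $\Pi$ to be uniformly bounded in terms of $\|h\|$. The next lemma
compensates for this.

\begin{lemma}\label{tail}
For $r\le2R$ we have $|\varphi_h|\le C(\|h\|\rho^{1/2}+\|Lh\|'\rho^2)$. Moreover,
\begin{equation}\label{comm}
|\Pi Lh-\eps^2\Delta_\zeta\Pi h|_\eps\le C\bigl(R^{-2}\|h\|+R^{-1}\|Lh\|'\bigr).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{close} and Lemma~\ref{radial}, for $r\le R^4$,
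\begin{equation}\label{pde}
(\eps^2\Delta_\zeta+\cD)\varphi_h=\varphi_{Lh}+O(\eps\rho^{1-\delta}\|h\|),
\end{equation}
and the error has the same bound in the norm $|\cdot|_\eps$. The right-hand side is
at most $C(\|Lh\|'+\eps R^4\|h\|)$, and $|\varphi_h|\le C\rho^2\|h\|$. By
Lemma~\ref{radial}, there is a fixed $r_1$ such that $r^{1/2}$, $r^2$ and $r^{5/2}$ are
supersolutions for $r\ge r_1$, with $\cD r^2\ge1$. Kato's inequality and the maximum
principle on $\Sigma\times[r_1,R^4]$ give
\[
|\varphi_h|\le C\bigl(\|h\|r^{1/2}+(\|Lh\|'+\eps R^4\|h\|)\,r^2
+\|h\|R^{-2}r^{5/2}\bigr).
\]
Since $\eps R^6\le1$, the first claim follows.

Now integrate \eqref{pde} against $\chi_R\,d\mu$. The error contributes
$O(\eps\|h\|)$. The term with $\cD$ becomes $\int\varphi_h\,\cD\chi_R\,d\mu$, where
$\cD\chi_R$ is supported in $[R,2R]$ and $\int|\cD\chi_R|\,d\mu\le CR^{-3}$. By the first
claim, this term is bounded by the right-hand side of \eqref{comm}. Its derivative
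along $\Sigma$ is $O(R^{-2}\|h\|)$, as $|\partial_y\varphi_h|\le C\rho\|h\|$. This
proves \eqref{comm}.
\end{proof}

\begin{prop}\label{linear}
For large $n$, the operator $\cP=L+\iota\Pi$ is an isomorphism from $C^{2,\alpha}$ to
$C^{0,\alpha}$ on invariant tensors, and
\[
\|h\|\le CR\,\|\cP h\|',\qquad \|Lh\|'\le C\|\cP h\|'.
\]
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{apriori}
\|h\|\le C\bigl(R\|Lh\|'+\sup|\Pi h|\bigr).
\end{equation}
If this fails, there is a sequence of $n\to\infty$, $\xi\in\cB$ and $h$ with $\|h\|=1$
for which $R\|Lh\|'$ and $\sup|\Pi h|$ tend to $0$. By the Schauder estimates, there
are points $p$ at which $\rho^\delta|h|\ge c>0$. After passing to a subsequence, one
of three cases occurs.

(i) \emph{$\rho(p)$ is bounded.} In standard charts, $h$ converges to a non-zero
tensor on $Y\times\R^2$ satisfying the hypotheses of Lemma~\ref{liou}. The limit is
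thus $\sum c_aZ_a$ with $(c_a)\ne0$. By Lemma~\ref{tail}, for each fixed $r_2$,
\[
\int_{r\ge r_2}\chi_R|\varphi_h|\,d\mu\le Cr_2^{-1/2}+CR\|Lh\|' .
\]
Hence $\Pi h\to(c_a)$ at the centre of the chart, a contradiction.

(ii) \emph{$\rho(p)\to\infty$ and $\eps\rho(p)\to0$.} Dilate by $1/\rho(p)$. The
components of $\rho(p)^\delta h$ in the coframe $dx,dy,\theta_0+n\eta$, suitably
scaled, converge to harmonic functions on $(\R^3\setminus0)\times\R^2$. These are
bounded by $C|x|^{-\delta}$ and are not all zero. As $\delta<1$, the singularities
are removable. The mean value property on large balls then shows that the
functions vanish, a contradiction.

(iii) \emph{$\eps\rho(p)$ is bounded below.} Return to the scale of $B$ and identify
$\eps(\theta_0+n\eta)$ with $\eta$. The maps $\Psi$ converge to a $C^{1,1}$
diffeomorphism, smoothly away from $\hat\Sigma$. The push-forwards of
$\eps^{-\delta}h$ converge to a non-zero solution of $\Delta_Lh=4h$ on
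$(\hat B,\hat g)$, away from a $C^{1,1}$ submanifold of codimension three. It grows at
most like the distance to the power $-\delta$, so the singularity is again
removable. But $\Delta_L-4$ is injective on $S^3\times S^3$. Indeed, on mixed tensors
it is $\nabla^*\nabla$, and none of these is parallel. On trace-free tensors of one
factor it is $\nabla^*\nabla+2$. On the two traces it is $\Delta-4$, and the
eigenvalues of $\Delta$ are $0,3,6,8,\dots$. This contradiction proves
\eqref{apriori}.

By \eqref{comm}, the section $(\eps^2\Delta_\zeta+1)\Pi h$ differs from $\Pi\cP h$ by
at most the right-hand side of \eqref{comm}. The maximum principle and interior
estimates on $\Sigma$ give
\[
|\Pi h|_\eps\le C\bigl(\|\cP h\|'+R^{-2}\|h\|+R^{-1}\|Lh\|'\bigr).
\]
Also $\|Lh\|'\le\|\cP h\|'+C|\Pi h|_\eps$. So for large $n$,
\[
|\Pi h|_\eps+\|Lh\|'\le C\bigl(\|\cP h\|'+R^{-2}\|h\|\b).
\]
Substituting this in \eqref{apriori} and absorbing $CR^{-1}\|h\|$ proves both
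estimates. Finally, $\cP$ is a compact perturbation of $L$, so it has index zero and
is an isomorphism.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Consider the gauge-fixed operator
\[
\Phi(h)=2\Ric(g+h)-4\eps^2(g+h)+\cL_{\beta(h)}(g+h)=2E+Lh+\mathcal Q(h).
\]
As $\rho\ge1$, for small $h_1,h_2$ the remainder satisfies
\[
\|\mathcal Q(h_1)-\mathcal Q(h_2)\|'\le C(\|h_1\|+\|h_2\|)\,\|h_1-h_2\| .
\]
The metric $g$ depends only on the smoothed displacement $\zeta$. We account for the
rest of $\xi$ through the section $a=-2(\xi-\zeta)/\eps$, and solve
\begin{equation}\label{mod}
\Phi(h)+\iota(\Pi h-a)=0 .
\end{equation}
This equation reads $\cP h=\iota a-2E-\mathcal Q(h)$. By \eqref{heat},
$|a|_\eps\le C\ell^2/\eps=C\eps^{19/20}$. Since $R^2\eps^{19/20}\to0$,
Lemma~\ref{error}, Proposition~\ref{linear} and the contraction mapping theorem give
a solution with
\begin{equation}\label{size}
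\|h\|\le C\eps^{17/20},\qquad\|Lh\|'\le C\eps^{19/20}.
\end{equation}
For fixed $n$, it depends continuously on $\xi$ when $\cB$ has the $C^2$ topology.

It remains to choose $\xi$ so that $\Pi h=a$. Applying $\Pi$ to \eqref{mod}, we obtain
\begin{equation}\label{red}
(\eps^2\Delta_\zeta+1)(\Pi h-a)=2\eps\,\mathcal S(\xi),\qquad
\mathcal S(\xi)=\cM(\zeta)+\Delta_\zeta(\xi-\zeta)+e(\xi),
\end{equation}
where
\[
-2\eps\,e(\xi)=2\bigl(\Pi E+\eps\cM(\zeta)\bigr)
+\bigl(\Pi Lh-\eps^2\Delta_\zeta\Pi h\bigr)+\Pi\mathcal Q(h).
\]
By Lemma~\ref{error}, \eqref{comm} and \eqref{size}, the three terms on the right have
norms $O(\eps^{1+1/50})$, $O(\eps^{1+1/20})$ and $O(\eps^{17/10})$. Undoing the dilation
costs a factor $\eps^{-\alpha}$, so $\|e(\xi)\|_{C^{0,\alpha}}\le C\eps^{1/100}$.

Since $\Sigma$ is balanced, both $\cM(\zeta)-J\zeta$ and
$(\Delta_\zeta-\Delta_0)(\xi-\zeta)$ are $O(\varrho^2)$ in $C^{0,\alpha}$. By
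\eqref{heat}, $(J-\Delta_0)(\xi-\zeta)$ is $O(\ell^{1-\alpha})$. Hence
\[
\|\mathcal S(\xi)-J\xi\|_{C^{0,\alpha}}\le C(\varrho^2+\eps^{1/100}).
\]
Fix $\varrho$ small, and then take $n$ large. By non-degeneracy, the map
$\xi\mapsto\xi-J^{-1}\mathcal S(\xi)$ is defined and sends $\cB$ to itself. The set
$\cB$ is convex and is compact in $C^2$. The map is continuous in this topology,
because $\mathcal S$ is continuous into $C^0$ and bounded in $C^{0,\alpha}$.
Schauder's fixed point theorem gives $\xi$ with $\mathcal S(\xi)=0$. Then $\Pi h=a$ by
\eqref{red}, and so $\Phi(h)=0$. This equation is elliptic, so the metric $G=g+h$ is
smooth.

Finally, we show that the gauge term vanishes. The contracted Bianchi identity,
applied to $\Phi(h)=0$, shows that $\beta(h)$ solves
\begin{equation}\label{vec}
\nabla^*\nabla X-\Ric_G(X)=0 .
\end{equation}
So does the Killing field $T$ which generates the circle action. Choose $c\in\R$ so
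that $X=\beta(h)-cT$ is $L^2$-orthogonal to $T$ over $\{s\ge s_0\}$, for a fixed small
$s_0$. Suppose that $X\ne0$ for a sequence of $n\to\infty$. Normalize
$\sup\rho^\delta|X|=1$ and pass to a limit as in Proposition~\ref{linear}. By
\eqref{size}, the limiting metrics are the same as before.

In case (i), Lemma~\ref{liou} applied to $X^\flat\,dy_1$ shows that the limit is zero.
Case (ii) is unchanged. In case (iii), the limit is an eigenform of the Hodge
Laplacian on 1-forms of $S^3\times S^3$, with eigenvalue 4. On $S^3$ the eigenvalues
are $0,3,8,\dots$ on functions and $3,4,8,\dots$ on 1-forms, where 4 corresponds to
the Killing fields. So the limit is a Killing field invariant under the circle and
$K$. By the hypothesis on $K$ it is a multiple of the Hopf field, and by
orthogonality it is zero. Each case contradicts the normalization.

Thus $\beta(h)=cT$ for large $n$, so $\cL_{\beta(h)}G=0$ and $\Ric(G)=2\eps^2G$. The
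metric $g_n=\eps^2G$ has $\Ric(g_n)=2g_n$, and its volume is $O(\eps)$ by \eqref{g} and
\eqref{size}. \qed

\section{Examples}\label{ex}

\begin{theorem}\label{quadrics}
For every $k\ge1$, the manifold $Q_k$ has a sequence of metrics with $\Ric(g)=2g$
whose volumes tend to zero. In particular, it has infinitely many pairwise
non-homothetic Einstein metrics of positive scalar curvature.
\end{theorem}

\begin{proof}
Combine Propositions~\ref{orbit} and~\ref{nondeg} with Theorem~\ref{main}. Homothetic
metrics with the same non-zero Einstein constant have the same volume.
\end{proof}

The Calabi--Yau threefold that we need is the compactified relative Jacobian of a
genus two pencil on a numerical Campedelli surface.

\begin{theorem}[{Shen \cite[Theorem A and Proposition 6.3]{Sh}}]\label{shen}
There is a simply-connected smooth projective threefold $X$ with trivial canonical
bundle, $h^{1,1}=h^{2,1}=2$ and torsion-free integral cohomology, such that
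$H^2(X,\Z)$ has a basis $\Theta,\sff$ with
\[
\sff^2=0,\quad\Theta^2\sff=2,\quad\Theta^3=2,\quad p_1\sff=0,\quad p_1\Theta=-16 .
\]
\end{theorem}

\begin{theorem}\label{cy}
The closed simply-connected $6$-manifold underlying $X$ admits both Ricci-flat metrics
with holonomy $SU(3)$ and infinitely many pairwise non-homothetic Einstein metrics of
positive scalar curvature.
\end{theorem}

\begin{proof}
The Ricci-flat metrics are given by Yau's theorem \cite{Ya}, and their holonomy is
$SU(3)$ because $X$ is simply-connected. The manifold $X$ is spin with $b^3=6$. For
$k=4$, the classes $\Theta=\sw+\sff$ and $\sff$ satisfy the relations of
Theorem~\ref{shen}, by \eqref{inv}. By Proposition~\ref{top} and Wall's theorem, $X$ is
diffeomorphic to $Q_4$. Now apply Theorem~\ref{quadrics}.
\end{proof}

\begin{remarks}
Taking powers of $X$ gives closed simply-connected manifolds with both Ricci-flat and
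positive Einstein metrics in every dimension divisible by 6.

When normalized to unit volume, the metrics of Theorem~\ref{cy} have positive Einstein
constants tending to zero. They are not K\"ahler, since $b^2(X)=2$ and so $X$ is not
diffeomorphic to a Fano threefold \cite[\S3]{Le}.
\end{remarks}

\appendix
\section*{Appendix. Extension of a displacement}

We prove Lemma~\ref{ext} by the usual method of extending jets with a mollifier. Regard
$\hat B$ as a submanifold of $\R^8$, where the circle and the lifts of $K$ act
linearly. For $y\in\hat\Sigma$ and $x\in N_y$, expand
\[
\exp_{\exp_y\zeta}(\nu_\zeta x)-\exp_yx=p_0+p_1(x)+p_2(x,x)+O(|x|^3).
\]
The $p_i$ are sections of fixed bundles over $\hat\Sigma$. Let $\Delta$ denote their
connection Laplacians, and replace $p_2(x,x)$ by $p_2(x,x)+|x|^2\Delta p_0$. Now $p_i$
involves at most $i$ derivatives of $\zeta$ and vanishes when $\zeta=0$. By
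\eqref{heat}, $\|p_i\|_{C^j}\le C_j\varrho\,\ell^{2-i-j}$ for $j\ge2-i$. The smoothing
property of the heat operator therefore gives
\[
\|e^{-s^2\Delta}p_i\|_{C^j}\le C_j\varrho\,(s+\ell)^{2-i-j}\qquad(j\ge2-i).
\]
With $s=|x|$, put
\[
u(y,x)=e^{-s^2\Delta}p_0+(e^{-s^2\Delta}p_1)(x)+(e^{-s^2\Delta}p_2)(x,x).
\]
This function is smooth. Because of the change made to $p_2$, it has the required
2-jet along $\hat\Sigma$. A derivative of order $j$ of $e^{-|x|^2\Delta}$ in $x$ is a sum
of terms $O(s^{2j'-j})\Delta^{j'}e^{-s^2\Delta}$ with $j/2\le j'\le j$. It follows that
$\|u\|_{C^2}\le C\varrho$ and $|\nabla^ju|\le C_j\varrho\,(s+\ell)^{2-j}$ for $j\ge2$.

Define $\Psi(\exp_yx)$ to be the nearest point of $\hat B$ to
$\exp_yx+\chi(s)u(y,x)$, and let $\Psi$ be the identity outside the support of $\chi$.
For small $\varrho$ this is a diffeomorphism satisfying (a) and (b). Each step of the
construction is equivariant and continuous in $\zeta$. \qed

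\end{document}
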